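\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Tv}{\check{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\MF}{MF}
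\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Loc}{Loc}

\begin{document}

\title[Mirror symmetry for del Pezzo surfaces]{Tropical Lagrangians and mirror symmetry for del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove homological mirror symmetry for the monotone Fukaya category of every del Pezzo surface, over every algebraically closed field. The summand with potential $w$ is the category of matrix factorizations of $W-w$, where $W$ is an explicit elliptic fibration. Tropical Lagrangian spheres are mirror to line bundles on the components of its reducible fibers. Woodward realized the integer eigenvalues of non-maximal modulus of quantum multiplication by the first Chern class as potentials of Lagrangian spheres. We show that the whole summand for such an eigenvalue is split-generated by an affine $ADE$ configuration of spheres, in every characteristic.
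\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mirror symmetry predicts that the Fukaya category of a Fano manifold $X$ is controlled by a single function, and that this function counts holomorphic disks. By the \emph{potential} $W_L$ of a monotone Lagrangian $L\subset X$ with a rank one local system we mean the count, weighted by holonomy, of Maslov index two disks through a generic point of $L$. The Lagrangians with potential $w$ form a $\Z/2$-graded $A_\infty$ category $\Fuk(X)_w$. It vanishes unless $w$ is an eigenvalue of quantum multiplication by $c_1(X)$.

For del Pezzo surfaces, Woodward \cite[Theorem 1.1]{W} used tropical disk counts to realize each integer eigenvalue of non-maximal modulus as the potential of a Lagrangian sphere. These spheres belong to \emph{Manin configurations}, whose intersections follow affine Dynkin diagrams. His argument takes the list of eigenvalues as given. The completeness of that list, and split-generation by the configurations, are announced there for a sequel.

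In this paper we determine the categories $\Fuk(X)_w$ themselves. To each del Pezzo surface we attach the Laurent polynomial $W$ in Table~\ref{tab:pot}. It extends to a proper function on a smooth surface $U$, the complement of an $I_d$ fiber in a rational elliptic surface, where $d$ is the degree of $X$; see Section~\ref{sec:mirror}. Write $D^\pi$ for the split-closed triangulated envelope and $\MF$ for the split-closed category of matrix factorizations.

\begin{theorem}\label{thm:hms}
Let $X$ be a del Pezzo surface with a monotone symplectic form, and let $k$ be an algebraically closed field of any characteristic. For every $w\in k$ there is an equivalence of $\Z/2$-graded $A_\infty$ categories
\[ D^\pi\Fuk(X)_w\simeq \MF(U,W-w). \]
The open-closed and closed-open maps are isomorphisms. In particular the generalized eigenspace $QH^*(X;k)_w$ is isomorphic as a ring to $HH^*(\MF(U,W-w))$.
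\end{theorem}

\begin{table}[ht]
\[
\begin{array}{|l|l|l|}
\hline
X & W & (m_e)\\ \hline
\PP^2 & x+y+1/(xy) & 1,1,1\\
\PP^1\times\PP^1 & (x+y)(1+1/(xy)) & 1,1,1,1\\
\Bl^1\PP^2 & x+y+xy+1/(xy) & 1,1,1,1\\
\Bl^2\PP^2 & (1+x+y)(1+1/(xy))-1 & 1,1,1,1,1\\
\Bl^3\PP^2 & (1+x)(1+y)(1+1/(xy))-2 & 1,1,1,1,1,1\\
\Bl^4\PP^2 & (1+x+y)(1+1/x)(1+1/y)-3 & 2,2,1,1,1\\
\Bl^5\PP^2 & (1+x)^2(1+y)^2/(xy)-4 & 2,2,2,2\\
\Bl^6\PP^2 & (1+x+y)^3/(xy)-6 & 3,3,3\\
\Bl^7\PP^2 & (1+x+y)^4/(xy)-12 & 4,4,2\\
\Bl^8\PP^2 & (1+x+y)^6/(xy^2)-60 & 6,3,2\\ \hline
\end{array}
\]
\caption{The potentials, and the multiplicities defined in Section~\ref{sec:mirror}}\label{tab:pot}
\end{table}

We call the integers in the middle column of Table~\ref{tab:spec}, and their images in $k$, the \emph{special values}. The fibers of $W$ over them are the \emph{special fibers}.

\begin{theorem}\label{thm:spheres}
Let $X$ and $k$ be as in Theorem~\ref{thm:hms}.
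\begin{enumerate}
\item The characteristic polynomial of $c_1(X)\star$ is the one in Table~\ref{tab:spec}. Thus over $\C$ the special values are the integer eigenvalues of non-maximal modulus.
\item For each special value $w$ there are Lagrangian spheres $L_\Theta$ of potential $w$, indexed by the components $\Theta$ of $W^{-1}(w)$, such that $L_\Theta$ is mirror to a line bundle on $\Theta$. Their intersection numbers $L_\Theta\cdot L_{\Theta'}=\Theta\cdot\Theta'$ are those of the affine Dynkin diagram of the listed type. These spheres split-generate $\Fuk(X)_w$.
\item Every other summand is split-generated by one monotone torus with finitely many local systems.
\item An integer is the potential of a Lagrangian sphere in $X$ if and only if it is special.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
\[
\begin{array}{|l|l|l|}
\hline
X & \text{special values} & \det(t-c_1(X)\star)\\ \hline
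\PP^2 & & t^3-27\\
\PP^1\times\PP^1 & 0\ (A_1) & t^2(t^2-16)\\
\Bl^1\PP^2 & & t^4+t^3-8t^2-36t-11\\
\Bl^2\PP^2 & -1\ (A_1) & (t+1)^2(t^3+t^2-18t-43)\\
\Bl^3\PP^2 & -2\ (A_2),\ -3\ (A_1) & (t+2)^3(t+3)^2(t-6)\\
\Bl^4\PP^2 & -3\ (A_4) & (t+3)^5(t^2-5t-25)\\
\Bl^5\PP^2 & -4\ (D_5) & (t+4)^7(t-12)\\
\Bl^6\PP^2 & -6\ (E_6) & (t+6)^8(t-21)\\
\Bl^7\PP^2 & -12\ (E_7) & (t+12)^9(t-52)\\
\Bl^8\PP^2 & -60\ (E_8) & (t+60)^{10}(t-372)\\ \hline
\end{array}
\]
\caption{Special values, root systems and characteristic polynomials}\label{tab:spec}
\end{table}

Parts (1) and (2) contain \cite[Theorem 1.1]{W}, since deleting a reduced component of a special fiber leaves a system of simple roots. The polynomials in (1) can also be extracted from the known Gromov--Witten invariants \cite{BM}. Here they come out of the proof.

Some cases of Theorem~\ref{thm:hms} were known. For the toric surfaces, which are those with $d\ge6$, see Evans--Lekili \cite{EL} and Smith \cite{Sm}, who allow any characteristic. In characteristic zero, Sanda \cite{Sa} computed the Fukaya category in degree five, and Sheridan \cite{Sh} treated the cubic surface using an orbifold mirror. To our knowledge the theorem is new in degrees one, two and four over any field, and in degrees three and five in positive characteristic. For $d\le4$ the critical locus of $W$ contains curves, so one cannot reduce to isolated singularities. The other direction of mirror symmetry, with coherent sheaves on $X$, is due to Auroux--Katzarkov--Orlov \cite{AKO}. We do not treat non-monotone forms or bulk deformations.

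\subsection{Disks leaving a Weinstein neighborhood}

We follow the strategy of Seidel \cite{Se} and Sheridan \cite{Sh}, and view the Fukaya category as a deformation of an exact one. The surface $X$ contains a monotone torus $T$ with Lagrangian disks attached. Their union has a Weinstein neighborhood $M$, whose wrapped Fukaya category is the derived category of $U$. Over $\C$, equivalences of this kind are due to Hacking--Keating \cite{HK} and Gammage--Le \cite{GL}, the latter building on \cite{STW}; see also \cite{BHOS}. We need an arbitrary field and the images of particular Lagrangians, so we give a proof in Section~\ref{sec:exact}. It is close to that of \cite{GL}, but is organized by Zariski descent, a method developed in \cite{Pa}.

The main step is to compute the effect of the holomorphic disks that leave $M$. For degree reasons this effect is encoded by one function on the formal neighborhood of a fiber of $W$. Such a function is determined by its restriction to any non-empty open set. On the open set of local systems on $T$, the mirror functor of Cho--Hong--Lau \cite{CHL} shows that it is the potential of $T$. Thus the only disk count that we need is the known one for $T$. Split-generation then follows from Ganatra's criterion \cite{Ga} and a Chern class computation.

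\subsection{Sample computations}

\begin{example}
In degree one the fiber of $W$ over $-60$ has Kodaira type $II^*$. Its component of multiplicity six is the curve $1+x+y=0$, which is mirror to a sphere whose tropical graph has a trivalent vertex. Three chains of five, two and one further spheres complete the affine $E_8$ diagram. Over $\C$ the only other critical point is $(1/3,2/3)$, with value $372$.
\end{example}

\begin{example}
For $d=4,3,2,1$ the two eigenvalues differ by $16$, $27$, $64$, $432$ respectively. So the $10-d$ spheres of Theorem~\ref{thm:spheres} split-generate the \emph{entire} Fukaya category exactly when the characteristic divides this number. In that case every monotone brane with non-zero Floer cohomology intersects one of them.
\end{example}

\subsection*{Conventions}
The monotone Fukaya category is that of \cite{RS,Sh}, with oriented spin Lagrangians. Functors are derived, and $D(\cdot)$ is the unbounded derived category. Put $R=k[x^{\pm1},y^{\pm1}]$ and $\Tv=\Spec R$. Let $\bT$ be the torus $T$ with its tautological rank one local system over $R=k[H_1(T)]$. We fix signs so that the differential of the $R$-dual $CF(L,\bT)^\vee$ squares to $W_T-W_L$. The opposite convention replaces $W-w$ by $w-W$ throughout.

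\section{Tropical Lagrangians and the mirror surface}

In this section we describe the surface $U$, and the Lagrangians that will correspond to its curves.

\subsection{The mirror surface}\label{sec:mirror}

Let $v$ be a primitive covector on the lattice of monomials. Choose a basis of monomials $z,\eta$ with $v(z)=0$ and $v(\eta)=1$. For $\eps\in k^\times$ and $m\ge1$ let $U(v,\eps,m)$ be the minimal resolution of
\[ \{\eta\eta'=(z-\eps)^m\}\subset\mathbb{G}_m\times\mathbb{A}^2 . \]
Equivalently, blow up $\Spec k[z^{\pm1},\eta]$ a total of $m$ times, each time at the point $z=\eps$ of the strict transform of $\{\eta=0\}$, and then delete this strict transform. The complement of $\Tv$ consists of the exceptional curves $E_1,\dots,E_m$, in order of appearance. The first $m-1$ are projective lines and form the \emph{chain}. The last is an affine line.

For an edge $e$ of the Newton polygon of $W$, let $v_e$ be its primitive inward normal, $\ell_e$ its lattice length, and $h_e$ its lattice distance from the origin. Put $m_e=\ell_e/h_e$. One checks from Table~\ref{tab:pot} that the part of $W$ on $e$ is a monomial times $(1+z)^{\ell_e}$, and that $\sum m_e=12-d$. All $h_e$ equal one for $d\ge3$. They are $1,1,2$ for $d=2$ and $1,2,3$ for $d=1$. Define
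\[ U=\bigcup_e U(v_e,-1,m_e), \]
where the charts are glued along $\Tv$.

\begin{lemma}\label{lem:regular}
The function $W$ is regular on $U(v,\eps,m)$ if and only if $v=v_e$, $\eps=-1$ and $m\le m_e$ for some edge $e$.
\end{lemma}

\begin{proof}
Write $W=\sum W_n(z)\eta^n$. It is regular if and only if $(z-\eps)^{-mn}$ divides $W_n$ for all $n<0$. The lowest $n$ that occurs is negative, and its coefficient is a monomial unless $v$ is some $v_e$. In that case $n=-h_e$ and the coefficient is a monomial times $(1+z)^{\ell_e}$. This proves necessity, and also sufficiency when $h_e=1$. For $d\le2$, with $w$ the special value, we have in suitable coordinates
\begin{equation}\label{eq:low}
W-w=(1+z+\eta)^{m_eh_e}\,z^{-h'}\eta^{-h_e},
\end{equation}
where $h'$ is the distance of another edge. The divisibility follows by expanding in $\eta$.
\end{proof}

\begin{lemma}\label{lem:compact}
There is a smooth projective rational surface $Y\supset U$ with $K_Y^2=0$ such that $D=Y-U$ is an anticanonical cycle of $d$ rational curves. The function $W$ extends to a morphism $Y\to\PP^1$ whose fiber over $\infty$ is the reduced curve $D$. For each edge with $h_e=1$, the curve $E_{m_e}$ is a section of $W$ over $\mathbb{A}^1$.
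\end{lemma}

\begin{proof}
For $d\ge3$ start with the smooth toric surface whose rays pass through the $d$ boundary lattice points of the polar polygon. For $d\le2$ start with $\PP^2$. Perform the $12-d$ blow-ups above. By Lemma~\ref{lem:regular} the polar divisor of $W$ is supported on the strict transform of the toric boundary. It has degree $\ell_e-m_eh_e=0$ on the component belonging to $e$, and degree zero on the others. So it is disjoint from the zero divisor, and $W$ is a morphism, of degree $h_e$ on the closure of $E_{m_e}$. For $d\ge3$ the polar divisor is reduced. For $d=2$ and $d=1$ its components have multiplicities $h_e$ and self-intersections $(-3,-3,-1)$ and $(-5,-2,-1)$. Contracting one, respectively two, of them gives $Y$.
\end{proof}

In particular the fibers of $W$ are connected. Each has a reduced component, since there is always an edge with $h_e=1$.

\begin{definition}
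A set $I$ of edges is \emph{balanced} if its normals have the form $\{v,-v\}$, or the form $\{v,v',-v-v'\}$ with $v,v'$ a lattice basis. Let $g_I$ be the binomial or trinomial, with coefficients one, whose Newton polygon has these inward normals and edges of length one. Let $C_I\subset U$ be the closure of $\{g_I=0\}$.
\end{definition}

Each $C_I$ is a projective line, and meets $E_1$ in each chart $e\in I$.

\begin{lemma}\label{lem:crit}
\begin{enumerate}
\item The components of the special fibers are the curves $C_I$ and the curves of the chains. They form the affine Dynkin diagrams in Table~\ref{tab:spec}. Unless $X$ is $\PP^2$ or $\Bl^1\PP^2$, every edge lies in a balanced set.
\item Outside the special fibers, $W$ has finitely many critical points, and they lie in $\Tv$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to monomials, the $g_I$ are the irreducible factors of $W-w$ for $w$ special. This is visible in Table~\ref{tab:pot}, together with the identity $xy(W+3)=(1+x+xy)(1+y+xy)$ in degree six. The last assertion of (1) is also read off from the table. Each chain is proper and meets some $C_I$, so it lies in a special fiber. The intersection numbers follow from the equations $g_I$.

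For (2), a point of $U-\Tv$ outside the special fibers lies on some $E_{m_e}$. If $h_e=1$ this curve is a section, so the point is not critical. Otherwise \eqref{eq:low} reads $W-w=\zeta^{h_e}z^{-h'}$ with $\zeta=(1+z+\eta)^{m_e}/\eta$. Where $\zeta\ne0$ on $E_{m_e}$, the functions $\zeta,z$ are local coordinates. Since $h_e$ and $h'$ are coprime, $dW\neq0$ there in every characteristic. Finally $W$ has no critical points near $D$ in $U$, because $d\log W$ has non-zero residues. So the critical locus is proper, and its part outside the special fibers is proper and affine.
\end{proof}

\subsection{Tropical Lagrangian spheres}

The following is the only disk count that we use.

\begin{theorem}[Vianna \cite{Vi}, Pascaleff--Tonkonog {\cite[Section 4]{PT}}]\label{thm:seed}
The surface $X$ contains a monotone Lagrangian torus $T\cong\R^2/\Z^2$ with potential $W$, and Lagrangian disks $\DD_{e,j}$, $j\in\Z/m_e$, with disjoint interiors in $X-T$. The disk $\DD_{e,j}$ is attached cleanly along a geodesic $\gamma_{e,j}=\{v_e=a_{e,j}\}$, with coorientation $v_e$.
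\end{theorem}

The torus is the monotone fiber of an almost toric fibration, and the disks lie over the segments joining it to the focus-focus values. See \cite{VW} for a tropical computation of $W$. We use only that the potential is $W$ in some basis and that the coorientations are the $v_e$ in some, possibly different, basis. We may take the geodesics to be distinct, and number them cyclically in the direction of decreasing $v_e$.

A neighborhood $M$ of $T\cup\bigcup\DD_{e,j}$ is the Weinstein domain obtained from the disk cotangent bundle of $T$ by attaching handles along the conormal lifts $\Lambda_{e,j}$ of the cooriented geodesics \cite{STW,PT}. Its completion contains $T^*T$ as an open set, and $\DD_{e,j}$ is the half-conormal of $\gamma_{e,j}$ with one point added. Suppose a Lagrangian in $T^*T$ agrees outside a compact set with a union of these half-conormals. Then it closes up to a compact Lagrangian, which the Liouville flow shrinks into $M$.

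\begin{definition}\label{def:spheres}
We define embedded Lagrangian spheres in $M$ as follows.
\begin{enumerate}
\item Let $1\le j<m_e$. Split $T^*T=T^*S^1\times T^*S^1$, with $v_e$ the first base coordinate. In the first factor take an arc that descends the positive ray over $a_{e,j+1}$, runs as a graph over the interval up to $a_{e,j}$, and ascends the positive ray there. Multiply it by the zero section of the second factor. The closure is $L_{e,j}$.
\item If $I=\{e,e'\}$ is balanced, the same construction with an arc joining the positive ray of $\gamma_{e,1}$ to the opposite ray of $\gamma_{e',1}$ gives $L_I$.
\item If $I$ is a balanced triple, take the Lagrangian pair of pants over the tripod with legs $v_e$, $e\in I$ \cite{Mi,Ma}. Over each leg it is the product of an arc and a circle. Bend the arc so that the end becomes the half-conormal of $\gamma_{e,1}$. The closure is $L_I$.
\end{enumerate}
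\end{definition}

These are tropical Lagrangians of the kind used in \cite{W}: their graphs are segments and tripods ending at focus-focus values. Each sphere meets the cocore of a handle transversally once if it uses the corresponding disk, and is otherwise disjoint from it.

Along $\gamma_{e,j}$, the tangent planes of the disk meet the cotangent fibers in constant dimension. So the Maslov index vanishes, and the fiber polarization of $T^*T$ extends to a stable polarization of $M$. The extension over each disk can be changed by $\pi_2(U/O)=\Z/2$, and we use this freedom to make $w_2$ of the polarization vanish. Its $w_1$ vanishes because it does on $T$. The wrapped Fukaya category $\cW(M)$ is then $\Z$-graded and untwisted. The spheres, and $T$ with any local system $\rho\in\Tv$, are graded objects of it.

\section{Mirrors of the tropical Lagrangians}\label{sec:exact}

In this section we compute $\cW(M)$ and locate our Lagrangians in it. We do not track the constants $g$ and $\eps_e$ in the following statement. They will be fixed in Corollary~\ref{cor:same}.

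\begin{theorem}\label{thm:exact}
There are $g\in GL(2,\Z)$, scalars $\eps_e\in k^\times$ and an equivalence
\[ \Phi:\Perf\cW(M)\to D^b\mathrm{Coh}(U'),\qquad U'=\bigcup_e U(gv_e,\eps_e,m_e), \]
with the following properties, for suitable gradings of the Lagrangians.
\begin{enumerate}
\item $\Phi(T,\rho)$ is the skyscraper at $\rho\in\Tv$. On compact exact branes, the $A_\infty$ functors $L\mapsto\Phi(L)|_{\Tv}$ and $L\mapsto CF(L,\bT)^\vee$ to $\Perf R$ are quasi-isomorphic.
\item $\Phi(L_{e,j})$ is a line bundle on the curve $E_j$ of the chart $e$.
\item $\Phi(L_I)$ is a line bundle on a projective line $C_I'$ that meets $E_1$ in each chart $e\in I$. The Newton polygon of $C'_I\cap\Tv$ has inward normals $gv_e$, $e\in I$, and edges of length one.
\end{enumerate}
\end{theorem}

\subsection{Sheaves on the core}

We use the theorem of Ganatra--Pardon--Shende \cite[Theorem 1.4]{GPS}, which holds over any commutative ring. It applies to a stably polarized real analytic Weinstein manifold with subanalytic core. It identifies $\Perf\cW^{\mathrm{op}}$ with the compact objects in the category $\cM$ of microlocal sheaves on the core, taking a cocore at a smooth point to the object corepresenting the microstalk there. Our attaching circles are analytic, and we take the attaching maps to be so. We drop the ``op'' by reversing all coorientations, which is a change of basis. Thus the microstalks of the object attached to a compact brane $L$ are its Floer complexes with the cocores of the handles, and its stalks on $T$ are its Floer complexes with the cotangent fibers.

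Let $\cS$ be the category of sheaves on $T$ with microsupport at infinity in $\bigcup\Lambda_{e,j}$. Microlocalization along $\Lambda_{e,j}$ is the functor
\[ \mu_{e,j}:\cS\to\Loc(\gamma_{e,j}),\qquad F\mapsto(\Gamma_{\{v_e\ge a_{e,j}\}}F)|_{\gamma_{e,j}} . \]
Cover the core by its intersection with $T^*T$ and the open disks. Since microlocal sheaves form a sheaf of categories,
\begin{equation}\label{eq:core}
\cM=\cS\times_{\prod\Loc(\gamma_{e,j})}\prod_{e,j}D(k).
\end{equation}
Each functor $D(k)\to\Loc(\gamma_{e,j})$ is, up to shift, the tensor product with a rank one local system. Call its monodromy $\eps_{e,j}$.

Let $\cS_e\subset\cS$ consist of the sheaves with microsupport at infinity in $\Lambda_e=\bigcup_j\Lambda_{e,j}$, and let $\cS_0=\Loc(T)$.

\begin{lemma}\label{lem:glue}
The left adjoints of the inclusions identify $\cS$ with the fiber product of the categories $\cS_e$ over $\cS_0$. The functor $\mu_{e,j}$ factors through the projection to $\cS_e$.
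\end{lemma}

\begin{proof}
Given a local system $V$ on $\gamma_{e,j}$, spread it over the half-open annulus $\{a_{e,j}\le v_e<a_{e,j-1}\}$ and extend by zero. For $m_e=1$ this is done on the torus cut open along the geodesic. The resulting sheaf $V'$ lies in $\cS_e$. For $F\in\cS$, the covector $v_e$ is not in the microsupport of $F$ over the open annulus. The microlocal Morse lemma \cite[Corollary 5.4.19]{KS}, \cite{RoS} therefore gives
\[ \Hom(V',F)=\Hom(V,\mu_{e,j}F). \]
Let $\cK_e$ be the localizing subcategory generated by the sheaves $V'$ for all $j$. Its right orthogonal consists of the sheaves whose microsupport misses $\Lambda_e$. Since $\cK_e\subset\cS_e$, the categories $\cK_e$ are mutually orthogonal.

So each $F$ lies in a functorial triangle $\bigoplus_eF_e\to F\to F_0$ with $F_e\in\cK_e$ and $F_0\in\cS_0$. An object of $\cS$ is thus the same as $F_0$ together with a map $F_0\to F_e[1]$ for each $e$. An object of $\cS_e$ is the same as these data for the single index $e$. This proves the first claim. The second holds because $\mu_{e,j}$ kills $\cK_{e'}$ for $e'\ne e$.
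\end{proof}

Hence $\cM$ is the fiber product over $\cS_0$ of categories $\cM_e$, defined as in \eqref{eq:core} using only the disks $\DD_{e,j}$.

\subsection{The elementary pieces}

Fix $e$ and put $m=m_e$. For $F\in\cS_e$ let $F_j$ be its stalk on the annulus between $\gamma_{e,j+1}$ and $\gamma_{e,j}$. Monodromy along the geodesics gives an automorphism $z$ of each $F_j$, and crossing $\gamma_{e,j}$ gives a map $s:F_{j-1}\to F_j$. These data determine $F$. So $\cS_e$ is the derived category of $\Z/m$-graded modules over
\[ A=k[z^{\pm1},s], \]
where $s$ has weight one. Up to shift, $\mu_{e,j}F$ is the weight $j$ part of the cone $F/s$. The projection to $\cS_0$ inverts $s$, and $\eta=s^m$ is a monodromy transverse to the geodesics.

The sheaf attached to $L_{e,j}$ lies in $\cS_e$. It has $F_j$ one-dimensional and all other $F_i$ zero. Its microlocalizations along $\Lambda_{e,j}$ and $\Lambda_{e,j+1}$ have the same monodromy, so $\eps_{e,j}=\eps_{e,j+1}$. Write $\eps=\eps_e$ for the common value. An object of $\cM_e$ is then a graded $A$-complex $F$, a graded $k$-complex $V$, and an isomorphism $F/s\simeq V$ over $k[z^{\pm1}]$, where $z$ acts on $V$ by $\eps$. Put
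\[ c=z-\eps,\qquad B=A[u]/(su-c), \]
with $u$ of weight $-1$. Note that $B/s=k[u]$.

\begin{lemma}\label{lem:piece}
The functor $N\mapsto(N,\,N\otimes_Bk[u])$ is an equivalence from the derived category of graded $B$-modules to $\cM_e$.
\end{lemma}

\begin{proof}
We suppress the weights. The forgetful functor $(F,V)\mapsto F$ is conservative and preserves sums. It suffices to show that the image of $B$ corepresents it, for then that image is a compact generator with endomorphisms $B$.

Represent $F$ by a cofibrant complex and the isomorphism by a surjective quasi-isomorphism $F/sF\to V$. Let $K$ be the kernel of $F\to V$. Then $cF\subset K$, and $s:F\to K$ is a quasi-isomorphism. The mapping complex from the image of $B$ is the homotopy fiber product of $\Hom_A(B,F)$ and $\Hom_k(k[u],V)$ over $\Hom_{k[z^{\pm1}]}(k[u],V)$. Using the free resolution $su-c:A[u]\to A[u]$ of $B$, it is the total complex of
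\[ \prod_{n\ge0}F\to\prod_{n\ge0}K,\qquad (f_n)\mapsto(sf_{n+1}-cf_n). \]
The kernel of the projection to $f_0$ has a complete filtration whose quotients are cones of $s:F\to K$. So it is acyclic, and the mapping complex is $F$.
\end{proof}

The weight zero part of $B$ is $B_0=k[z^{\pm1},\eta,\eta']/(\eta\eta'-c^m)$, with $\eta'=u^m$. Let $U_e'$ be the minimal resolution of $\Spec B_0$, and let $\cV_j$ be the globally generated line bundle on it with sections $B_j$. The McKay correspondence \cite[Section 3]{VdB}, which is toric here and holds in any characteristic, says that $\bigoplus\cV_j$ is a tilting bundle. It gives a $B_0$-linear equivalence $\cM_e\simeq D(U'_e)$ with $B(j)\mapsto\cV_j$. For $1\le j<m$, the simple module of weight $j$ goes to $\cO_{E_j}(-1)[1]$.

Under this equivalence the projection to $\cS_0$ is restriction to the open torus $\Spec k[\pi_1T]$. Zariski descent now gives $\cM\simeq D(U')$ with $U'=\bigcup U'_e$. Passing to compact objects defines $\Phi$, and part (2) of Theorem~\ref{thm:exact} is proved.

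\subsection{Tori and the remaining spheres}

\begin{proof}[Proof of Theorem~\ref{thm:exact}(1)]
The module $CF(-,\bT)$ over $\cW(M)$ is an object of $\cM$ with an action of $R$. It vanishes on the cocores of the handles, and has rank one over $R$ on a cotangent fiber. After a shift it is therefore the pushforward of $\cO_{\Tv}$ along a morphism $\alpha$ from $\Tv$ to the open torus of $U'$. Hence
\[ CF(L,\bT)\simeq\Hom_R(\alpha^*\Phi(L),R), \]
and $\Phi(T,\rho)$ is the skyscraper at $\alpha(\rho)$. Any morphism of tori is a homomorphism followed by a translation. The group $HF((T,\rho),\bT)=H^*(T;\rho^{-1}\otimes R)$ is one-dimensional, so the scheme-theoretic fibers of $\alpha$ have length one. Thus $\alpha$ is an isomorphism. We use it to identify the open torus with $\Tv$, and this produces $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}(3)]
Put $G=\Phi(L_I)$, and let $N$ be the perfect graded $B$-complex describing it on the chart $e$. If $e\notin I$ then $N/s=0$, so the support of $G$ misses $U'_e-\Tv$.

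If $e\in I$ then $N/s$ is one-dimensional, of weight one. So it is a shift of $k[u]/(u-u_0)$, where $u_0=0$ if $m\ge2$. A minimal free resolution of $N$ near this point reduces modulo $s$ to a minimal resolution over $k[u]$. It therefore has the form $\phi:B\to B(-1)$, with $\phi\equiv u-u_0$ modulo $s$. So near $U'_e-\Tv$, the object $G$ is a shift of the cokernel of $\phi:\cO\to\cV_{-1}$. The bundle $\cV_{-1}$ is generated by $u$ and $s^{m-1}$. Their ratio $c/\eta$ is a coordinate on $E_1$ and is infinite on the other exceptional curves. Hence $\phi$ vanishes on a smooth curve crossing $E_1$ transversally at one point, and meeting no other exceptional curve. In the toric chart this is a single branch transverse to $\{\eta=0\}$.

Every curve $C$ in the support of $G$ is proper. Otherwise $C$ is affine and $\Ext^*(\cO_C,G)$ is infinite-dimensional, which is impossible as $L_I$ is compact. So the branches at infinity of $C\cap\Tv$ are among those just found. The corresponding normals sum to zero, and no proper non-empty subset of the normals in $I$ does. Hence the support contains exactly one curve $C_I'$, with the stated Newton polygon. Being defined by a binomial or trinomial, it is a projective line.

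It remains to exclude contributions of finite length in $\Tv$. We have $\Ext^*(G,G)=H^*(S^2)$. On a smooth surface, the terms $\Ext^1(H^nG,H^nG)$ survive in the spectral sequence computing $\Ext^1(G,G)$, so they vanish. A non-zero sheaf $H$ of finite length has $\chi(H,H)=0$, hence $\Ext^1(H,H)\ne0$. So $G$ is a shifted sheaf. A zero-dimensional subsheaf at a point $p$ would give a non-scalar endomorphism $G\to k_p\to G$. Thus $G$ is pure, and generically of length one along $C_I'$. It is therefore a line bundle on $C_I'$.
\end{proof}

We will use the following generation statement twice.

\begin{lemma}\label{lem:devissage}
Let $Z$ be a connected union of projective lines in a noetherian $k$-scheme $S$. A line bundle on each component and the skyscraper at any one point of $Z$ generate all complexes in $D^b\mathrm{Coh}(S)$ supported on $Z$.
\end{lemma}

\begin{proof}
A line bundle and a skyscraper generate $D^b\mathrm{Coh}(\PP^1)$. We thus obtain all sheaves on one component, including the skyscrapers where it meets the others, and by connectedness all sheaves on every component. Any coherent sheaf supported on $Z$ has a finite filtration by such sheaves.
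\end{proof}

\section{Holomorphic disks leaving the neighborhood}

We now show that the disks leaving $M$ deform the exact category by the function $W$.

\subsection{Positivity}

Let $\lambda$ be the Liouville form on $M$, and write $[\omega]=\tau c_1(X)$ with $\tau>0$. The polarization gives a relative Chern class $c_1(X,M)$. We have
\begin{equation}\label{eq:mono}
[\omega,\lambda]=\tau c_1(X,M)\in H^2(X,M;\R).
\end{equation}
Indeed, the difference comes from $H^1(M;\R)$, which injects into $H^1(T;\R)$ and then into $H^2(X,T;\R)$. It vanishes there because $T$ is monotone.

The monotone Fukaya category does not depend on the perturbation data. For our branes we choose Hamiltonian terms supported in the interior of $M$, and almost complex structures of contact type on a collar of $\partial M$. They are otherwise generic. This suffices for transversality, since every polygon has boundary in the interior of $M$ and no non-constant sphere lies in the collar. For a polygon $u$ put $n(u)=\langle c_1(X,M),[u]\rangle\in\Z$.

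\begin{lemma}\label{lem:positive}
Every Floer polygon has $n(u)\ge0$, with equality if and only if it lies in $M$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the part of the domain mapping outside a generic level of the collar. The contact type condition gives $\int_{\partial\Sigma}u^*\lambda\le0$, as in \cite[Lemma 7.2]{AS}. By \eqref{eq:mono},
\[ \tau n(u)=\int_\Sigma u^*\omega-\int_{\partial\Sigma}u^*\lambda\ge\int_\Sigma u^*\omega. \]
The right side is positive unless $\Sigma$ is empty.
\end{proof}

Weight each polygon by $q^{n(u)}$, where $q$ has degree two. By the index formula the resulting operations are $\Z$-graded, and by the lemma they are polynomial in $q$. Disk bubbling gives $\mu^1\mu^1=\pm q(W_L-W_{L'})$ on $CF(L,L')[q]$. The term linear in $q$ shows that
\begin{equation}\label{eq:equal}
W_L=W_{L'}\quad\text{whenever}\quad \Ext^*(\Phi(L),\Phi(L'))\ne0 .
\end{equation}
A finite collection $\cL$ of our branes with a common potential $w$ thus defines a graded $A_\infty$ category $\cA_q$ over $k[q]$. At $q=0$ it is a full subcategory $\cA_0$ of $\cW(M)$. At $q=1$ it is a full subcategory of $\Fuk(X)_w$. The part of the operations linear in $q$ is a Hochschild cocycle of degree zero.

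\subsection{Lifting functors}

Let $\cC$ be a dg category with bounded morphism complexes, linear over a commutative $k$-algebra containing an element $f$. Let $\cC_f$ be the following dg category over $k[q]$. Its objects are pairs $(E,\delta)$, where $\delta\in q\End(E)[q]$ has degree one and $d\delta+\delta^2=qf$. Its morphism complexes are $\Hom(E,E')[q]$, with the differential twisted by $\delta$ and $\delta'$.

Given an $A_\infty$ functor $\Psi:\cA_0\to\cC$, an \emph{$f$-lift} of $\Psi$ is a graded $k[q]$-linear $A_\infty$ functor $\cA_q\to\cC_f$ reducing to $\Psi$. Write $HH^*(\Psi)$ for the cohomology of the complex of natural transformations from $\Psi$ to itself. It receives a map $\Psi_*$ from $HH^*(\cA_0)$, and multiplication by $f$ is an element of $HH^0(\Psi)$. Let $\kappa\in HH^0(\cA_0)$ be the class of the cocycle above, with its sign chosen as in the next proof.

\begin{lemma}\label{lem:lift}
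If $\Psi$ has an $f$-lift then $\Psi_*\kappa=f$. Conversely, if $\Psi_*\kappa=f$ and $HH^{<0}(\Psi)=0$, then $\Psi$ has an $f$-lift.
\end{lemma}

\begin{proof}
A lift is a series $\Psi+q\Psi_1+q^2\Psi_2+\cdots$, where $\Psi_n$ is a Hochschild cochain of degree $1-2n$ and the length zero terms give $\delta$. It must solve the $A_\infty$ functor equation with target $\cC[q]$ and curvature $qf$. Suppose the equation holds modulo $q^n$. The coefficient of $q^n$ in the error is then a cocycle of degree $2-2n$, and changing $\Psi_n$ changes it by an arbitrary coboundary. For $n=1$ its class is $\pm(f-\Psi_*\kappa)$, where the universal relative sign is absorbed into $\kappa$. For $n\ge2$ it has negative degree. Each component of the resulting series is a polynomial in $q$, since the morphism complexes are bounded.
\end{proof}

\begin{lemma}\label{lem:hh}
Let $Z\subset U'$ be closed and $V\subset U'$ open. Let $\Psi:\Perf_Z(U')\to D(V)$ be the restriction functor on perfect complexes supported on $Z$. Then $HH^{<0}(\Psi)=0$, and $HH^0(\Psi)$ is the ring of functions on the formal completion $\widehat V$ of $V$ along $Z$. This identification is compatible with shrinking $V$.
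\end{lemma}

\begin{proof}
By \cite{To}, natural transformations are morphisms of integral kernels. The kernel of $\Psi$ is $\Delta_*\Gamma_Z\cO_V$, where $\Delta$ is the diagonal and $\Gamma_Z$ is local cohomology. By adjunction,
\[ HH^*(\Psi)=\Ext^*(\Delta_*\Gamma_Z\cO_V,\Delta_*\cO_V)=\Ext^*_V(\Gamma_Z\cO_V,\Delta^!\Delta_*\cO_V). \]
The complex $\Delta^!\Delta_*\cO_V$ has cohomology $\Lambda^pT_V$ in degree $p=0,1,2$. For a vector bundle $\mathcal E$ one has $\Ext^*(\Gamma_Z\cO_V,\mathcal E)=H^*(\widehat V,\mathcal E)$. The lemma follows.
\end{proof}

\subsection{The deformation class}

We apply these lemmas to pairs $(Z,\cL)$ of two kinds.
\begin{enumerate}
\item[(i)] $Z$ is a finite subset of a level set of $W$ in $\Tv$, and $\cL$ consists of the branes $(T,\rho)$ for $\rho\in Z$.
\item[(ii)] $Z$ is a connected component of the union of the curves $C'_I$ and the chains in $U'$. The collection $\cL$ consists of the spheres mirror to the components of $Z$, and one brane $(T,\rho)$ with $\rho\in Z\cap\Tv$.
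\end{enumerate}
In case (ii) the set $Z\cap\Tv$ is non-empty, since every chain meets some $C'_I$. In both cases the branes have a common potential $w$. In case (ii) this follows from \eqref{eq:equal} and the connectedness of $Z$. By Theorem~\ref{thm:exact} and Lemma~\ref{lem:devissage}, $\Phi(\cL)$ split-generates $\Perf_Z(U')$. So Lemma~\ref{lem:hh} applies to $\Phi|_{\cA_0}$ by Morita invariance, and $\Phi_*\kappa$ is a function on the formal completion of $U'$ along $Z$.

\begin{proposition}\label{prop:class}
The rational function $W$ is regular near $Z$, and $\Phi_*\kappa=W-w$.
\end{proposition}

\begin{proof}
Count the polygons with one side on $\bT$, again with weights $q^{n(u)}$. As in \cite{CHL}, this makes $L\mapsto CF(L,\bT)^\vee[q]$ an $A_\infty$ functor from $\cA_q$ to matrix factorizations of $q(W-w)$ over $R$. By Lemma~\ref{lem:positive} it is a $(W-w)$-lift of the corresponding functor on $\cA_0$. By Theorem~\ref{thm:exact}(1), that functor is $\Phi$ followed by restriction to $\Tv$. Lemmas~\ref{lem:lift} and~\ref{lem:hh} now show that $\Phi_*\kappa=W-w$ on the part of the formal completion lying in $\Tv$.

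Write $W-w=a/b$, where $a,b$ are sections of a line bundle on $U'$ and $b$ is invertible on $\Tv$. The section $b\,\Phi_*\kappa-a$ vanishes on a non-empty open subset of each connected component of a regular formal scheme. So it vanishes identically. Hence $b$ divides $a$ in the completed local ring at each point of $Z$, and by faithful flatness in the local ring itself.
\end{proof}

\begin{corollary}\label{cor:same}
Unless $X$ is $\PP^2$ or $\Bl^1\PP^2$, we have $U'=U$, and the sets $Z$ of kind (ii) are the special fibers.
\end{corollary}

\begin{proof}
Every edge lies in a balanced set, so every component of $U'-\Tv$ meets some $Z$ of kind (ii). By Proposition~\ref{prop:class}, $W$ has no pole on $U'$. Lemma~\ref{lem:regular} gives $\eps_e=-1$, and a permutation $\sigma$ of the edges with $gv_e=v_{\sigma(e)}$ and $m_e\le m_{\sigma(e)}$. Summing over $e$ shows that these inequalities are equalities. So $U'=U$. The permutation $\sigma$ preserves balanced sets. The curve $C'_I$ has the Newton polygon of $g_{\sigma(I)}$ and meets the toric boundary at the points $z=-1$, so it equals $C_{\sigma(I)}$. Now apply Lemma~\ref{lem:crit}(1).
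\end{proof}

\section{Fukaya categories of del Pezzo surfaces}

In this section we prove Theorems~\ref{thm:hms} and~\ref{thm:spheres}. Fix a critical value $w$ of $W:U\to\mathbb{A}^1$, and put $f=W-w$ and $U_w=f^{-1}(0)$. If $w$ is special let $Z=U_w$. Otherwise let $Z$ be the set of critical points in $U_w$, which is a finite subset of $\Tv$ by Lemma~\ref{lem:crit}. In the second case $\Perf_Z(U')=\Perf_Z(U)$, whether or not $U'=U$. Let $\cL$ be the corresponding collection of branes, and let $\cA(w)\subset\Fuk(X)_w$ be the full subcategory on $\cL$.

\subsection{Matrix factorizations}

We use the following facts, which hold for a non-constant function on a smooth variety over any field \cite{EP,Or}. The category $\MF(U,f)$ consists of the compact objects in the coderived category of quasi-coherent factorizations, and factorizations by injective sheaves compute its morphisms. A coherent sheaf on $U_w$ is a factorization with one term and zero differential. This identifies the homotopy category of $\MF(U,f)$ with the split closure of $D^b\mathrm{Coh}(U_w)/\Perf(U_w)$. It is split-generated by the sheaves supported on any closed set containing the singular locus of $U_w$.

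\begin{proposition}\label{prop:embed}
There is an equivalence $D^\pi\cA(w)\simeq\MF(U,f)$ taking $L$ to the sheaf $\Phi(L)$. If $w$ is special, the spheres in $\cL$ already split-generate.
\end{proposition}

\begin{proof}
Represent each sheaf $G=\Phi(L)$ by an injective resolution $J^0\to J^1\to J^2$ on $U$, and let $\cC$ be the dg category of these complexes. By Proposition~\ref{prop:class} and Lemmas~\ref{lem:lift} and~\ref{lem:hh}, $\Phi$ has an $f$-lift $\cA_q\to\cC_f$. On morphisms, the lift is a map of bounded below complexes of free graded $k[q]$-modules which is a quasi-isomorphism modulo $q$. So $q$ acts bijectively on the cohomology of its cone. That cohomology is bounded below, hence zero. Inverting $q$ and setting $q=1$, we obtain a fully faithful functor from $\cA(w)$ to factorizations of $f$ by injective sheaves.

The image of $L$ is $(J,d+\delta)$, where $\delta$ lowers the degree in $J$ by one and $d\delta+\delta d=f$. Thus $G\subset J^0$ is a subfactorization. The quotient is an extension of the contractible factorizations $J^0/G\to dJ^0$ and $J^1/dJ^0\to J^2$. So the image of $L$ is isomorphic to $G$.

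These sheaves generate all sheaves on $U_w$ supported on $Z$. This is clear if $Z$ is finite, and follows from Lemma~\ref{lem:devissage} with $S=U_w$ otherwise. Hence they split-generate $\MF(U,f)$. If $w$ is special, apply Lemma~\ref{lem:devissage} instead with a smooth point of $U_w$, which exists because the fiber has a reduced component. Its skyscraper is perfect, hence zero in $\MF(U,f)$. So the line bundles alone split-generate.
\end{proof}

\subsection{Counting Hochschild cohomology}

Let $\mathcal H_p$ be the homology sheaves of the Koszul complex $(\Lambda^\bullet T_U,\iota_{dW})$. They are supported on the critical locus, which is proper. Let $\chi_w$ be the contribution of the fiber $U_w$ to $\sum_p(-1)^p\chi(\mathcal H_p)$.

\begin{lemma}\label{lem:euler}
The category $\cA(w)$ is homologically smooth, and $HH^*(\cA(w))$ has Euler characteristic $\chi_w$. Moreover $\sum_w\chi_w=12-d$.
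\end{lemma}

\begin{proof}
The first two claims follow by the standard argument \cite{LP}. We recall it to show that the characteristic plays no role. Remove the other singular fibers from $U$, which does not change $\MF(U,f)$. Put $\tilde f=f\otimes1-1\otimes f$ on $U\times U$. The singular locus of $\tilde f^{-1}(0)$ lies in $Z\times Z$. External products of sheaves on the components of $Z$ generate all sheaves supported there, since these components are points or projective lines. By duality and the K\"unneth formula, $\MF(U\times U,\tilde f)$ is therefore the category of perfect bimodules over $\MF(U,f)$. The diagonal bimodule is represented by its object $\cO_\Delta$. So $\MF(U,f)$ is smooth, and its Hochschild cohomology is $\End(\cO_\Delta)$.

Compute the latter with an injective resolution of $\cO_\Delta$, filtered by canonical truncation. The resulting spectral sequence of sheaves begins with $\mathcal Ext^p(\cO_\Delta,\cO_\Delta)=\Lambda^pT_U$. The local Koszul factorization of $\tilde f$ shows that the first differential is $\pm\iota_{dW}$. The next page consists of the sheaves $\mathcal H_p$, and the Euler characteristic is $\chi_w$.

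For the last claim use Lemma~\ref{lem:compact}. The form $dW=W\,d\log W$ is a section of $\Omega^1_Y(\log D)(D)$. It does not vanish along $D$, since $d\log W$ has residue $-1$ on each branch. Applying Riemann--Roch to its Koszul complex, and using $K_Y+D=0$ and $D^2=0$, we get
\[ \sum_w\chi_w=c_2\bigl(\Omega^1_Y(\log D)(D)\bigr)=c_2\bigl(\Omega^1_Y(\log D)\bigr)=c_2(Y)-d=12-d. \qedhere \]
\end{proof}

\subsection{Proofs of the main theorems}

We use Ganatra's automatic generation theorem \cite{Ga}, which for monotone manifolds allows coefficients of any characteristic; see also \cite{Sa}. Let $\cA\subset\Fuk(X)_w$ be a homologically smooth full subcategory. Then the open-closed map $HH_*(\cA)\to QH^*(X;k)_w$ is injective, and $HH^*(\cA)$ is dual to $HH_*(\cA)$. So
\begin{equation}\label{eq:ganatra}
\dim HH^{\mathrm{even}}(\cA)\le\dim QH^{\mathrm{even}}(X;k)_w .
\end{equation}
If equality holds, then $\cA$ split-generates $\Fuk(X)_w$, and the open-closed and closed-open maps are isomorphisms.

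\begin{proof}[Proof of Theorem~\ref{thm:hms}]
Sum over the critical values $w$ of $W$. By Lemma~\ref{lem:euler} and \eqref{eq:ganatra},
\[ 12-d=\sum_w\chi_w\le\sum_w\dim HH^{\mathrm{even}}(\cA(w))\le\sum_w\dim QH^*(X;k)_w\le12-d, \]
since $12-d$ is the total Betti number of $X$. So equality holds throughout. Each $\cA(w)$ therefore split-generates $\Fuk(X)_w$, and Proposition~\ref{prop:embed} gives the equivalence. If $w$ is not a critical value then $QH^*(X;k)_w=0$, and both categories vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
(1) The characteristic polynomial has integer coefficients, so we may take $k=\C$. By the last proof the multiplicity of $w$ is $\chi_w$. An isolated critical point contributes its Milnor number. By Lemma~\ref{lem:crit}, the critical points outside the special fibers are found by solving $dW=0$ on $\Tv$. For $d\ge3$ they lie on $x=y$, and in the order of Table~\ref{tab:pot} they are given by
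\[ x^3=1,\quad x^2=1,\quad x^4+x^3=1,\quad x^3=x+1,\quad x=1,\quad x^2=x+1,\quad x=1,\quad x=1. \]
For $d=2$ and $d=1$ they are $(1/2,1/2)$ and $(1/3,2/3)$. All are non-degenerate, and their values are the simple roots in Table~\ref{tab:spec}. The rest of the total $12-d$ belongs to the special value. In degree six there are two special fibers, with three and two nodes.

(2) and (3) The generation statements and the mirror sheaves are given by Proposition~\ref{prop:embed} and the proof of Theorem~\ref{thm:hms}. With the orientations determined by the gradings,
\[ L_\Theta\cdot L_{\Theta'}=-\chi\bigl(\Phi(L_\Theta),\Phi(L_{\Theta'})\bigr)=\Theta\cdot\Theta', \]
and Lemma~\ref{lem:crit} identifies the diagram.

(4) Take $k=\C$. Special values occur by (2). If $w$ is not special, then by the proof of (1) the fiber $U_w$ is smooth or has a single node. So $\MF(U,W-w)$ is zero or is the category of $\Z/2$-graded vector spaces. In either case the endomorphisms of any object have Euler characteristic a perfect square. A Lagrangian sphere $L$ has $\chi(HF(L,L))=2$, so its potential is not $w$.
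\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} M.~Abouzaid and P.~Seidel, An open string analogue of Viterbo functoriality, \emph{Geom. Topol.} 14 (2010).

\bibitem{AKO} D.~Auroux, L.~Katzarkov and D.~Orlov, Mirror symmetry for del Pezzo surfaces: vanishing cycles and coherent sheaves, \emph{Invent. Math.} 166 (2006).

\bibitem{BM} A.~Bayer and Yu.~Manin, (Semi)simple exercises in quantum cohomology, arXiv:math/0103164.

\bibitem{BHOS} J.~Beimler, M.~Hu, W.~Olsen and V.~Shende, Mirror symmetry for the Painlev\'e character varieties, arXiv:2606.04965.

\bibitem{CHL} C.-H.~Cho, H.~Hong and S.-C.~Lau, Localized mirror functor constructed from a Lagrangian torus, \emph{J. Geom. Phys.} 136 (2019).

\bibitem{EP} A.~Efimov and L.~Positselski, Coherent analogues of matrix factorizations and relative singularity categories, \emph{Algebra Number Theory} 9 (2015).

\bibitem{EL} J.~Evans and Y.~Lekili, Generating the Fukaya categories of Hamiltonian $G$-manifolds, \emph{J. Amer. Math. Soc.} 32 (2019).

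\bibitem{GL} B.~Gammage and I.~Le, Mirror symmetry for truncated cluster varieties, arXiv:2103.12232.

\bibitem{Ga} S.~Ganatra, Automatically generating Fukaya categories and computing quantum cohomology, arXiv:1605.07702.

\bibitem{GPS} S.~Ganatra, J.~Pardon and V.~Shende, Microlocal Morse theory of wrapped Fukaya categories, \emph{Ann. of Math.} 199 (2024).

\bibitem{HK} P.~Hacking and A.~Keating, Homological mirror symmetry for log Calabi--Yau surfaces, with an appendix by W.~Lutz, \emph{Geom. Topol.} 27 (2023).

\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{LP} K.~Lin and D.~Pomerleano, Global matrix factorizations, \emph{Math. Res. Lett.} 20 (2013).

\bibitem{Ma} D.~Matessi, Lagrangian pairs of pants, \emph{Int. Math. Res. Not.} (2021).

\bibitem{Mi} G.~Mikhalkin, Examples of tropical-to-Lagrangian correspondence, \emph{Eur. J. Math.} 5 (2019).

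\bibitem{Or} D.~Orlov, Formal completions and idempotent completions of triangulated categories of singularities, \emph{Adv. Math.} 226 (2011).

\bibitem{Pa} J.~Pascaleff, Examples of homological mirror symmetry via Zariski descent, arXiv:2611.14310.

\bibitem{PT} J.~Pascaleff and D.~Tonkonog, The wall-crossing formula and Lagrangian mutations, \emph{Adv. Math.} 361 (2020).

\bibitem{RS} A.~Ritter and I.~Smith, The monotone wrapped Fukaya category and the open-closed string map, \emph{Selecta Math.} 23 (2017).

\bibitem{RoS} M.~Robalo and P.~Schapira, A lemma for microlocal sheaf theory in the $\infty$-categorical setting, \emph{Publ. Res. Inst. Math. Sci.} 54 (2018).

\bibitem{Sa} F.~Sanda, Computation of quantum cohomology from Fukaya categories, arXiv:1712.03924.

\bibitem{Se} P.~Seidel, Fukaya categories and deformations, \emph{Proceedings of the ICM}, Vol.~II, Beijing, 2002.

\bibitem{STW} V.~Shende, D.~Treumann and H.~Williams, On the combinatorics of exact Lagrangian surfaces, arXiv:1603.07449.

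\bibitem{Sh} N.~Sheridan, On the Fukaya category of a Fano hypersurface in projective space, \emph{Publ. Math. IH\'ES} 124 (2016).

\bibitem{Sm} J.~Smith, Superfiltered $A_\infty$-deformations of the exterior algebra, and local mirror symmetry, \emph{J. Lond. Math. Soc.} 104 (2021).

\bibitem{To} B.~To\"en, The homotopy theory of dg-categories and derived Morita theory, \emph{Invent. Math.} 167 (2007).

\bibitem{VdB} M.~Van den Bergh, Three-dimensional flops and noncommutative rings, \emph{Duke Math. J.} 122 (2004).

\bibitem{VW} S.~Venugopalan and C.~Woodward, Tropical disk potential for almost toric manifolds, arXiv:2604.03161.

\bibitem{Vi} R.~Vianna, Infinitely many monotone Lagrangian tori in del Pezzo surfaces, \emph{Selecta Math.} 23 (2017).

\bibitem{W} C.~Woodward, Holomorphic disks and tropical Lagrangians, arXiv:2604.27079.

\end{thebibliography}

\end{document}
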